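\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\cD}{\mathcal D}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cR}{\mathcal R}\newcommand{\cB}{\mathcal B}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Eff}{\operatorname{Eff}}\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pp}[1]{\bigskip\noindent{\bf (#1)}\qquad}
\newcommand{\fin}{\hfill$\Box$\par}
\begin{document}
\title{The reduced versal base space of a three-dimensional toric Gorenstein singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\pp{1.1}
Let $P$ be a lattice polygon. The cone over it defines a three-dimensional toric Gorenstein singularity $Y$, and we are interested in the base space of its versal deformation. If all edges of $P$ are primitive, then $Y$ is isolated, and this space was found by Altmann \cite{A1}. Its components correspond to the maximal Minkowski decompositions of $P$. Longer edges make $T^1_Y$ infinite-dimensional. In \cite{A2}, Altmann located its homogeneous pieces and lifted the one-dimensional ones to one-parameter families. He asked which of these families share a component, and what the general fibers are.

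Corti, Filip and Petracci \cite{CFP} conjectured that the smoothing components correspond to the $0$-mutable Laurent polynomials with Newton polygon $P$. Filip \cite{F1} found the versal deformation in the multiples of the Gorenstein degree. In \cite{F2}, the work closest to ours, he combines the one-parameter families along which a given Laurent polynomial can be mutated into one family. He shows that it is a smoothing exactly for $0$-mutable polynomials, and he conjectures that all components come from maximally mutable polynomials. These constructions leave open whether there are further components, and how the components meet.

\pp{1.2}
Our aim is to determine the {\em entire reduced versal base space for every $P$}. Theorem (2.4) identifies it, up to smooth factors, with the germ of an explicit affine variety $Z_P$. This has the following consequences.
\begin{itemize}
\item The irreducible components, smoothing or not, correspond to the ``prime decompositions'' of $P$. Each has a smooth normalization (2.3). This gives a precise form to the correspondence predicted in \cite{F2}.
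\item The number of singular points of the general fiber can be read off from the decomposition (6.1).
\item One-parameter families from the infinite series of \cite{A2} share a component if and only if some Laurent polynomial is mutable along all of them (6.2). The ``if'' part is Filip's.
\item Smoothing components need not be normal (6.3), although the strong form of Conjecture B in \cite{CFP} predicts that they are smooth.
\end{itemize}
We do not determine the nilpotent structure of the base, and we give no equations for the total space.

\pp{1.3}
For the proof, we regard $Y$ as a one-parameter deformation of a cusp singularity, that is, as an arc in the versal base of the cusp. Section 3 describes the relevant part of this base by periods, using Looijenga's compactification by Inoue surfaces \cite{L1}. In Section 4 we identify the rational surfaces that occur; they are blow-ups of the kind used in \cite{CFP}. Section 5 turns the periods into toric coordinates and deforms the arc.

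The orbit sums in (5.2) follow \cite{L2}, and the description of toric arc spaces by divisors with values in a monoid goes back to \cite{BNS}. Periods of cusp smoothings are also studied in \cite{EF} and in the recent preprint \cite{SC}. We do not use these two papers, but Section 3 may overlap with them, and we claim no priority for it.

\section{A model for the base space}

\pp{2.1} {\em Notation:}
Let $\ell_je_j$ be the edge vectors of $P\subseteq\R^2$ in cyclic order, with $e_j$ primitive, and let $n_j$ be the primitive inner normals. For a lattice polygon $Q$ put $\eta_Q(n):=-\min\langle Q,n\rangle$. The dual of the cone $\sigma$ over $P\times\{1\}$ has the generators $s^j=[n_j,\eta_P(n_j)]$ and contains $R^*=[0,1]$. We denote the corresponding monomials on $Y$ by $z_j$ and $u$. The toric boundary is $\partial Y=[u=0]$. The $j$-th {\em axis} is the one-dimensional orbit with coordinate $z_j$. Along it, $Y$ has the equation $xy=u^{\ell_j}$.

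\pp{2.2}
A Laurent polynomial $0\neq f\in\C[\Z^2]$ is {\em admissible} if its Newton polygon (possibly a segment or a point) has edge vectors $\ell_j(f)\,e_j$ with $\ell_j(f)\geq0$, and if the part of $f$ on the $j$-th edge is a unit times $(1+\chi^{e_j})^{\ell_j(f)}$. Let $f_{j,k}$ be the part of $f$ at lattice distance $k$ from this edge. The {\em type} $\mu(f)$ consists of the numbers
\[
\mu_{j,0}:=\ell_j(f),\qquad
\mu_{j,p}:=\ell_j(f)-\min_k\big(\ord_{1+\chi^{e_j}}f_{j,k}+pk\big)\quad(p\geq1).
\]
We have $0\leq\mu_{j,p}\leq\max\{0,\ell_j(f)-p\}$. Factors of admissible polynomials are admissible, and $\mu(fg)=\mu(f)+\mu(g)$. The inequality $\mu_{j,p}\leq\ell_j(f)-q$ says that $(1+\chi^{e_j})^{q-pk}$ divides $f_{j,k}$ whenever $q>pk$. If $f$ has Newton polygon $P$, this is mutability in degree $qR^*-p\,s^j$.

Write $\mu\preceq\mu'$ if $\mu_{j,p}\leq\mu'_{j,p}$ for all $j,p$, with equality for $p=0$.

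{\bf Definition:} {\em A type $\mu\neq0$ is prime if every admissible $f$ with $\mu(f)\preceq\mu$ is irreducible and has type $\mu$. A prime decomposition of $P$ is an unordered family $\cD=(\mu^1,\dots,\mu^r)$ of prime types, repetitions allowed, with $\sum_i\mu^i_{j,0}=\ell_j$ for all $j$. We put $\mu(\cD):=\sum_i\mu^i$.}

Thus $\cD$ is a Minkowski decomposition of $P$ together with a prime type on each summand. There are finitely many prime decompositions. By induction on $\sum\mu_{j,p}$, every type is $\succeq$ a sum of prime types.

\pp{2.3}
Consider the affine space of all tuples $F=(F_{j,p})_{0\leq p<\ell_j}$ of polynomials in a variable $w$, where $F_{j,0}$ is monic of degree $\ell_j$, and $\deg F_{j,p}<\ell_j$ for $p\geq1$. Its origin is given by $F_{j,0}=w^{\ell_j}$ and $F_{j,p}=0$. For $p\geq\ell_j$ we set $F_{j,p}:=0$.

{\bf Definition:} {\em $Z_P$ is the set of those $F$ such that for every $c\in\C$ there is an admissible $f$ with $\mu(f)\preceq(\ord_cF_{j,p})_{j,p}$.}

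For a prime decomposition $\cD$, let $Z_\cD$ be the set of those $F$ for which there are $c_1,\dots,c_r\in\C$ such that $\prod_i(w-c_i)^{\mu^i_{j,p}}$ divides $F_{j,p}$ for all $j$ and all $p\geq0$.

{\bf Proposition:} {\em $Z_P$ is closed. Its irreducible components, and those of its completion at the origin, are the $Z_\cD$, and they are distinct. The normalization of $Z_\cD$ is an affine space of dimension
\[
r+\sum_j\sum_{p=1}^{\ell_j-1}\big(\ell_j-\mu_{j,p}(\cD)\big).
\]}

{\bf Proof:}
By the last sentence of (2.2), $Z_P=\bigcup_\cD Z_\cD$. Parametrize $Z_\cD$ by the $c_i$, up to permutations of equal types, and by the quotients $F_{j,p}/\prod_i(w-c_i)^{\mu^i_{j,p}}$. This is a finite map from an affine space of the stated dimension, with a single point over the origin. At a general point the $c_i$ are distinct, and $\ord_{c_i}F_{j,p}=\mu^i_{j,p}$ for $p<\ell_j$. Hence the map is birational. If such a point lies in $Z_{\cD'}$, then each $\mu^i$ is $\succeq$ the sum of the members of $\cD'$ placed at $c_i$. Since $\mu^i$ is prime, $\cD'=\cD$.\fin

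\pp{2.4}
For a vector space $V$, let $\hat V$ be the smooth functor $A\mapsto\mathfrak m_A\otimes V$ on Artin rings. A {\em finite model} of a deformation functor is the formal spectrum $\cN$ of a complete local noetherian $\C$-algebra such that some functor maps smoothly both to $\cN$ and to the given one. Then the versal base agrees with $\cN$ up to factors $\hat V$, and its components are those of $\cN$. As always for versal families, whether a deformation lies on a given component does not depend on the choice of a classifying map.

{\bf Theorem:} {\em For every lattice polygon $P$, the deformation functors of $Y$ and of its formal germ at the origin have a common finite model $\cN$ such that $\cN_{\rm red}$ is isomorphic to the completion of $Z_P\times\C^k$ at the origin, for some $k$.

In particular, the irreducible components of the versal base correspond bijectively to the prime decompositions of $P$, and their normalizations are smooth.}

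The proof occupies Sections 3--5. If all $\ell_j$ equal one, then $F_{j,0}=w-c_j$, and $Z_P$ is the arrangement of linear spaces known from \cite{A1}, times a line.

\pp{2.5} {\bf Example:}
The cone over $\mathbb P(1,2,3)$ belongs to the triangle with vertices $(0,0)$, $(3,0)$, $(0,2)$, so $(\ell_1,\ell_2,\ell_3)=(3,1,2)$. It has no proper Minkowski summands, and its admissible polynomials are the multiples of $(1+x)^3+(1+y)^2-1+a\,xy$. The triple $(\mu_{1,1},\mu_{1,2},\mu_{3,1})$ equals $(1,0,1)$ for $a=2$, it equals $(2,1,0)$ for $a=3$, and it is $(2,1,1)$ otherwise. The first two types are prime. On $Z_P$ we have $F_{j,0}=(w-c)^{\ell_j}$ and $F_{1,1}(c)=0$. With
\[
t_\alpha:=F_{3,1}(c),\qquad t_\beta:=F'_{1,1}(c),\qquad t_\gamma:=F_{1,2}(c),
\]
the remaining equations are $t_\alpha t_\beta=t_\alpha t_\gamma=0$. We recover the two known components (cf.\ \cite{CFP}).

\section{Periods of a deformed cusp}

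\pp{3.1}
Let $V$ be a smooth rational surface with a negative definite anticanonical cycle $D=\sum D_i$. Blowing up nodes of $D$ will make no difference. The lattice $\Lambda\subseteq\Pic V$ orthogonal to all $D_i$ is hyperbolic. Its dual $\Lambda^*$ is a quotient of $\Pic V$ and gives the characters $\xi^\gamma$ of the torus $T:=\Lambda\otimes\C^*$. For $\xi\in T$ we define $\omega=\omega(\xi)\in\Lambda_\R$ by $\omega\cdot\gamma=-\log|\xi^\gamma|$.

By a $(-2)$-curve we always mean one disjoint from $D$. The pair is {\em generic} if there is none. The {\em exceptional classes} are those of the $(-1)$-curves $E\not\subseteq D$ on a generic deformation, and $C\subseteq\Lambda_\R$ is the cone of classes that are nef there. {\em Roots} are the classes of $(-2)$-curves on deformations of the pair, and $W$ is their reflection group. We use the following facts (\cite[\S2]{Fr1}, \cite{GHK}).
\begin{itemize}
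\item Exceptional classes, roots and $C$ are invariant under monodromy and under $W$.
\item A root whose line bundle is trivial on $D$ belongs to the root system generated by the $(-2)$-curves of $V$.
\item Inside the positive cone, the nef cone of $V$ is a fundamental domain for the action of the reflections in these curves on the generic nef cone.
\end{itemize}
Define the {\em depth} $d(\omega):=\inf_E\omega\cdot E$, taken over the exceptional classes. For $L>0$ put $C_L:=[d>L]$ and $T_L:=\omega^{-1}(C_L)$.

{\em The set $C_L$ is open and convex, and it lies in $C$ and in the positive cone.} Indeed, let $H$ be ample on a generic pair. The minimal model program with scaling gives $t>0$ such that $H-tD=H+tK_V$ is a non-negative combination of contracted curves and, possibly, of the fiber of a ruling. This ruling has a reducible fiber. Hence $H$ is a non-negative combination of the $D_i$ and of exceptional classes, and so these suffice to test nefness. Now choose a small divisor $D'>0$ supported on $D$ with $D'\cdot D_i<0$ for all $i$. If $d(\omega)\geq L$, then $\omega$ and $\omega-D'$ are nef, so $\omega^2\geq-(D')^2>0$. Openness follows because, locally in the positive cone, only finitely many $E$ have $\omega\cdot E$ below a given bound.

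\pp{3.2}
Let $(X_0,o)$ be a cusp singularity. We recall its compactification from \cite[Chapter III]{L1}. It lies on an Inoue surface $\bar V_0$, which contains no compact curve and has one more singular point, the dual cusp $o'$. The smooth part is the quotient of $\mathbb H\times\C$ by a lattice of real translations and a map $(\zeta_1,\zeta_2)\mapsto(\varepsilon\zeta_1,\varepsilon^{-1}\zeta_2)$. With $\zeta_k=x_k+iy_k$, the function $\tau:=y_1y_2$ tends to $+\infty$ at $o$ and to $-\infty$ at $o'$.

The universal deformation $(\bar V_s)$ of $\bar V_0$ that is trivial near $o'$ has as its base the semiuniversal base $S$ of $X_0$. Since $\bar V_0$ has no vector fields, it is universal at the nearby points, too. Resolving $o'$ gives surfaces $V_s$ with a constant neighborhood of an anticanonical cycle $D$. Call $s$ {\em good} if $V_s$ has at most rational double points. Then its minimal resolution is a pair as in (3.1). The {\em bad} points form an analytic subset, and their fibers contain a cusp or a simple elliptic singularity.

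Fix a small ball $B\subseteq S$ and a connected component $S^\circ$ of its good locus having $0$ in its closure. Choose base points on the $D_i$. Restriction of line bundles to $D$ then gives the period point $\xi\in\operatorname{Hom}(\Pic,\C^*)$. Its values on the $D_i$ do not depend on $s$, so we can choose the base points such that $\xi\in T$ throughout $S^\circ$. For $\beta\in\Lambda$,
\[
\xi^\beta=\exp\Big(2\pi i\int_{\hat\beta}\Omega_s\Big).
\]
Here $\hat\beta$ is a cycle off $D$ representing $\beta$, unique up to multiples of the class of a torus around a node of $D$. The form $\Omega_s$ has simple poles along $D$ and integral $1$ over this torus \cite[\S3]{Fr2}.

Let $\tilde S\to S^\circ$ be the connected ramified covering that trivializes the monodromy on $H^2$. Over $s$, its local Galois group is the Weyl group $W_s\subseteq W$ of the singularities of $V_s$. By simultaneous resolution and the local Torelli theorem (\cite{L1}, \cite[\S3]{Fr2}), the period map $\Pi:\tilde S\to T$ is a local isomorphism. The depth $d(s)$ and the square $\omega(s)^2$ are functions on $S^\circ$.

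\pp{3.3} {\bf Lemma:} {\em For small $s$, every compact curve in $\bar V_s$ passes through $o'$. For the appropriate orientation of $D$, we have $d(s)\to\infty$ as $s\to0$.}

{\bf Proof:}
Let $g_1$ be a smooth function that equals $1$ on $(-\infty,-1]$ and $0$ on $[1,\infty)$, with $g_1'$ even and negative in between. Then $g_2(\tau):=-2\int_\tau^\infty x\,g_1'(x)\,dx$ is positive on $(-1,1)$ and zero elsewhere. The form
\[
\theta:=g_1(\tau)\,(y_1\,dx_2-y_2\,dx_1)+g_2(\tau)\,dx_1/y_1
\]
descends to $\bar V_0\setminus o'$, and a direct calculation gives
\[
d\theta(v,Jv)=-g_1'\,\big|y_2\,d\zeta_1(v)+y_1\,d\zeta_2(v)\big|^2+g_2\,\big|d\zeta_1(v)\big|^2/y_1^2 .
\]
This is positive definite for $|\tau|<1$ and zero elsewhere. The function $1/|\tau|$ shows that $[\tau\neq0]\cup\{o,o'\}$ is Stein. So there is a smooth function $\varphi$ on $\bar V_0$ that is strictly plurisubharmonic near $[|\tau|\geq1/2]\cup\{o,o'\}$. After scaling $\varphi$ down, $\kappa:=d\theta+dd^c\varphi$ is positive on all complex tangent lines.

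Extend $\theta$ and $\varphi$ to the family, unchanged near $o'$, and with $\theta=0$ and $\varphi$ strictly plurisubharmonic near $o$. For small $s$, the form $\kappa_s$ is then exact on $\bar V_s\setminus o'$, and it dominates a fixed Hermitian metric on complex lines. This proves the first claim. In particular, the smooth fibers $V_s$ are generic pairs.

Let $E$ be an exceptional curve on such a fiber. It meets $D$ in one point. There are toric coordinates $(x,y)$ at this point in which $D=[x=0]$ and $\theta$ is a constant multiple of $\log|x|\,d\arg y-\log|y|\,d\arg x$. The constant is the same for all $D_i$ if the coordinates $y$ are chosen compatibly with an orientation of $D$. By Stokes' theorem, $\int_E\kappa_s$ is a fixed non-zero multiple of $\log|y(E\cap D)|$. For one of the two orientations we get
\[
\omega(s)\cdot E\;\geq\;c\cdot\operatorname{area}(E)-c'
\]
with $c>0$ and $c'$ independent of $E$ and $s$. As $s\to0$, these areas tend to infinity uniformly in $E$. Otherwise, Bishop's compactness theorem would give a compact curve in $\bar V_0$. The resulting bound on $\omega\cdot E$ extends to all good $s$ by continuity.\fin

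\pp{3.4} {\bf Lemma:} {\em Let $s\in S^\circ$ tend to $s_0\in\bar B$.
\begin{itemize}
\item[(i)] If $s_0\neq0$, then $d(s)$ stays bounded above.
\item[(ii)] If $s_0$ is bad, then $\omega(s)^2\to\infty$.
\end{itemize}}

{\bf Proof:}
(i) This is clear for good $s_0$. Otherwise, the minimal resolution $V'$ of $\bar V_{s_0}$ has $-K=D+D'$, where $D'\neq0$ lies over the new non-rational points. Moreover $\chi(\cO_{V'})<\chi(\cO_{V_{s_0}})=1$. An irrational ruled surface contains no cycle of rational curves, so $V'$ is of class VII.

Suppose that $V'$ is minimal. By \cite{Na}, a minimal surface of class VII with two cycles is a hyperbolic Inoue surface, while on one with a cycle and an elliptic curve the cycle has square zero. Hence $D'$ is the cycle dual to $D$, and $V_{s_0}$ has a singularity isomorphic to $X_0$. In a semiuniversal deformation this happens only over the origin \cite{HM}.

Thus $V'$ contains a $(-1)$-curve. It meets $D$ by (3.3), and therefore it misses $D'$. Resolving the rational double points simultaneously, we can deform it to a $(-1)$-curve $E$ on all nearby fibers. The point $E\cap D$ moves only a little, so $\omega(s)\cdot E$ is bounded.

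(ii) On a fixed collar around $D$, the form $\operatorname{Im}\Omega_s$ is exact, with a primitive that is continuous in $s$. Cutting off this primitive gives a closed form that vanishes near $D$ and represents $\omega(s)/2\pi$. Hence $\omega(s)^2=2\pi^2\int\Omega_s\wedge\bar\Omega_s+O(1)$, where we integrate outside a fixed neighborhood of $D$. The form $\Omega_{s_0}$ is not square integrable at a non-rational point. Now apply Fatou's lemma.\fin

\pp{3.5} {\bf Proposition:} {\em For large $L$, every connected component $\tilde S_L$ of $\Pi^{-1}(T_L)$ is $W$-invariant and is a finite unramified covering of $T_L$.}

{\bf Proof:}
By (3.4)(i), we can take $L$ larger than all depths near $\partial B$. Let $K\subseteq T_L$ be compact. The image of $\Pi^{-1}(K)$ in $S^\circ$ stays away from $\partial B$, and by (3.4)(ii) also from the bad points. So it is relatively compact. The monodromy group acts properly discontinuously on the positive cone, hence $\Pi^{-1}(K)$ is compact. Thus $\Pi$ is a proper local isomorphism over $T_L$.

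For a root $\delta$, the convex $W$-invariant set $C_L$ meets $\delta^\perp$. Hence $\xi^\delta=1$ at some point of $\tilde S_L$. By (3.1), the reflection in $\delta$ lies in the group $W_s$ fixing this point.\fin

\pp{3.6}
We have $\pi_1(T_L)=\Lambda$. {\em Assume that loops in $\tilde S_L$ generate this group}; for our cusps this is shown in (4.3). Then $\tilde S_L=T_L$, and we obtain a bounded holomorphic map
\[
\Phi:T_L\longrightarrow S^\circ .
\]
It identifies $T_L/G$ with a connected component of $[d>L]\subseteq S^\circ$, where $G$ is the stabilizer of $\tilde S_L$ in the monodromy group. The normal subgroup $W\subseteq G$ contains all stabilizers of points. So $T_L/W\to T_L/G$ is unramified.

For $\gamma\in C^\vee\cap\Lambda^*$, the orbit sum $\Theta_\gamma:=\sum_{\gamma'\in W\gamma}\xi^{\gamma'}$ converges on $T_L$.

{\bf Lemma:} {\em Let $\phi$ be a holomorphic map from a closed disc to a small neighborhood of $0\in S$ that sends the boundary into $\Phi(T_L)$. Off the finitely many bad points, $\phi$ lifts to $T_L/W$, and each $\Theta_\gamma$ extends holomorphically to the whole disc. At a bad point with local coordinate $x$ we have $\xi^\gamma=x^{\lambda'\cdot\gamma}\cdot(\mbox{unit})$, as a Puiseux series, with a rational class $0\neq\lambda'\in C$.}

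{\bf Proof:}
By (3.3) and connectedness, all good points of the disc map to $\Phi(T_L)$. On a punctured neighborhood of a bad point, the singularities of the fibers are constant. So its universal covering lifts to a map $\xi:\mathbb H\to T_L$ with $\xi(\zeta+1)=g\,\xi(\zeta)$ for some $g\in G$. The function $\zeta\mapsto\omega(\zeta)\cdot\omega(i)$ is positive and harmonic. By the Poisson formula, its value $g^k\omega(i)\cdot\omega(i)$ at $i+k$ is $o(k^2)$. For an isometry of infinite order of a hyperbolic lattice, these numbers grow at least quadratically. Hence $g$ has finite order. It then fixes a point of $C_L$, hence a point of $T_L$, and so $g\in W$. Thus the lift to $T_L/W$ exists.

For $\gamma\in C^\vee$, the function $\xi^\gamma$ is bounded, and it is single-valued in a fixed root of $x$. This gives the expansion, with $\lambda'\in C$. We have $\lambda'\neq0$ by (3.4)(ii). By the maximum principle, the series $\Theta_\gamma$ converges uniformly across the puncture.\fin

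\section{Toric families containing a cusp}

\pp{4.1}
We return to $P$. Fix an integer $m$ and put $k_j:=m\ell_j$. Resolve the toric surface of $P$, and blow it up $k_j$ times at the point $\chi^{e_j}=-1$ of the $j$-th boundary divisor, always on the strict transform of this divisor. We obtain a surface $\Sigma$ with an anticanonical cycle $D$. Let $\psi$ be the function that is linear on the cones of the normal fan of $P$ and has $\psi(n_j)=1$. We take $m$ so large that
\begin{itemize}
\item $m>\ell_j$ for all $j$, and $D$ is negative definite;
\item $m\eta_P-\psi$ is strictly convex on the normal fan;
\item the lattice $\Lambda_0:=\{(\mu_j)\in\bigoplus_j\Z\mid\sum\mu_je_j=0\}$ is generated by the edge lengths $(\ell_j(Q))$ of lattice Minkowski summands $Q$ of $mP$.
\end{itemize}
Let $E_{j,1},\dots,E_{j,k_j}$ be the exceptional classes of these blow-ups, and let $[Q]$ be the toric class of a polygon $Q$. On $\Lambda$, the classes $\gamma_{j,p}:=E_{j,p+1}+\dots+E_{j,k_j}$ give coordinates
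\[
\mu_{j,p}:=\gamma_{j,p}\cdot\mu\qquad(0\leq p<k_j),
\]
subject only to $(\mu_{j,0})\in\Lambda_0$. For $p\geq1$, the unit vectors are the $(-2)$-curves $\delta_{j,p}:=E_{j,p}-E_{j,p+1}$. All line bundles from $\Lambda$ are trivial on $D$ \cite[\S2]{GHK}. Hence the set $\Delta$ of $(-2)$-curves of $\Sigma$ is a system of simple roots for $W$.

Let $\Eff\subseteq\Lambda$ be the monoid of classes of effective divisors disjoint from $D$. The minimum in (2.2) is the valuation of $f$ along the $p$-th exceptional divisor. Therefore $\Eff$ is generated by the $\delta_{j,p}$ and by the types $\mu(f)$ of those admissible $f$ that satisfy $\mu_{j,k_j}(f)=0$ for all $j$. Here $\mu(f)$ is the class of the strict transform of $[f=0]$. The last condition is automatic if $\ell_j(f)\leq k_j$. We put
\[
\Gamma:=\{\gamma\in\Lambda^*\mid\gamma\cdot\Eff\geq0\}.
\]
It contains all $\gamma_{j,p}$. Every $\gamma\in\Gamma$ is an integral combination of them, with non-negative coefficients for $p\geq1$.

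\pp{4.2} {\bf Lemma:} {\em
\begin{itemize}
\item[(i)] $\Gamma$ consists of those $\gamma\in C^\vee\cap\Lambda^*$ that are non-negative on $\Delta$.
\item[(ii)] Let $\mu$ have entries in $\N\cup\{\infty\}$, with $(\mu_{j,0})\in\Lambda_0$. Then $\gamma\cdot\mu\geq0$ for all $\gamma\in\Gamma$ if and only if $\mu'\preceq\mu$ for some $\mu'\in\Eff$.
\end{itemize}}

{\bf Proof:}
For $H\in\Lambda$ we use the sequence $0\to\cO(K+H)\to\cO(H)\to\cO_D\to0$.

{\em (a) A nef class $0\neq H\in\Lambda$ has a multiple in $\Eff$.} If $H^2>0$, then $H^1(K+H)=0$. If $H^2=0$, the sequence gives $h^1(H)\geq1$, so $h^0(H)\geq2$. By the Hodge index theorem, the moving part is proportional to $H$, and its general member misses $D$.

Irreducible curves off $D$ are nef or lie in $\Delta$. Every rational interior point of $C$ is $W$-conjugate to a nef class, and so is a nef class plus a non-negative combination of $\Delta$. Together with (a), this proves (i).

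{\em (b) If $kH\in\Eff$ with $k>0$, then $H\in\Eff$.} Choose a member of $|kH|$ disjoint from $D$. After subtracting curves from $H$, we may assume that its multiplicities are less than $k$. Let $\Sigma'$ be the normalized cyclic covering branched along it. Then $\cO(-H)$ is a summand of the direct image of $\cO_{\Sigma'}$, and the preimage $D'$ of $D$ is a union of cycles. Since $\Pic^0\Sigma'$ is proper and $\Pic^0D'$ is affine, $H^1(\cO_{\Sigma'})\to H^1(\cO_{D'})$ vanishes. So does $H^1(-H)\to H^1(\cO_D)$, and so does its dual $H^0(\cO_D)\to H^1(K+H)$. Thus $H$ has a section without zeros on $D$.

{\em (c) Conclusion.} In (ii), ``if'' is clear. Conversely, first let $\mu$ be finite. It lies in the closure of the cone spanned by $\Eff$. The coefficients of the negative part of a Zariski decomposition are lower semicontinuous, so the negative part of $\mu$ is supported on $\Delta$. By (a) and (b), $\mu\in\Eff$.

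In general, let $\pi$ be the orthogonal projection along those $\delta_{j,p}$ for which $\mu_{j,p}=\infty$. To any other curve it adds a non-negative combination of these. Hence $\pi$ preserves $\Q_{\geq0}\Eff$, and dually it preserves $\Q_{\geq0}\Gamma$. So the well-defined class $\pi\mu$ is non-negative on $\Gamma$. It agrees with $\mu$ in the finite entries. Round up its other entries and apply the finite case.\fin

\pp{4.3}
Let $mP=Q_1+\dots+Q_r$ be a lattice Minkowski decomposition, and write $\eta_i:=\eta_{Q_i}$. It defines a toric algebra with the $\C[v_1,\dots,v_r]$-basis
\[
z_n:=\chi^n\prod_iv_i^{\eta_i(n)}\qquad\big(n\in(\Z^2)^*\big).
\]
Put $z_j:=z_{n_j}$ and $h:=\sum_jz_j$. For $c\in\C^r$, consider the surface
\[
X_c:=[\,v_1=h-c_1,\ \dots,\ v_r=h-c_r\,].
\]
The subfamily $c_1=\dots=c_r$, and in particular $X_0$, does not depend on the decomposition. For $mP=P+\dots+P$ we get $X_c=[u=\prod_i(h-c_i)]\subseteq Y$. Letting the $c_i$ run through the $m$-th roots of a constant, we obtain the fibers of the function
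\[
w:=h^m-u:\ Y\longrightarrow\C .
\]

{\bf Proposition:} {\em $X_0$ is a cusp. The nearby fibers of $w$ give good points of a component $S^\circ$ whose pairs are deformations of $(\Sigma,D)$, and the assumption of (3.6) holds. The period point of these fibers satisfies
\[
\xi^\gamma=w^{\lambda\cdot\gamma}\cdot(\mbox{unit})\qquad\mbox{with}\qquad
\lambda:=[P]-\frac1m\sum_{j,p}E_{j,p}\ \in\ \operatorname{int}C .
\]}

\pp{4.4} {\bf Proof:}
We consider small $c$, with all $|c_i|$ of comparable size.

{\em Step 1: Rescaling.} For small $\epsilon>0$, substitute $\epsilon^{\psi(n)}z_n$, $\epsilon v_i$, $\epsilon c_i$ for $z_n$, $v_i$, $c_i$. Since $m\eta_P-\psi$ is strictly convex, the product $z_nz_{n'}$ acquires a positive power of $\epsilon$ unless $n$ and $n'$ lie in a common cone. So at every small scale $\epsilon$ with $|c|=O(\epsilon)$, the surface $X_c$ is a small deformation of $\partial Y$. Near the $j$-th axis it is given, in coordinates $(x,y,h)$, by
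\[
xy=\epsilon^{\kappa_j}\prod_i(h-c_i)^{\ell_j(Q_i)}\qquad(\kappa_j>0).\tag{$*$}
\]
Choose a smooth function $\rho>0$ of $(z_j)\neq0$ that is positively homogeneous of degree one and equals $|h|$ in narrow cones around the coordinate axes. By the above, $X_0\setminus0$ is smooth near $0$ and transversal to the levels of $\rho$. Thus $X_0$ is a normal singularity, and we may use $[\rho\leq\epsilon_0]$ as its Milnor ball.

{\em Step 2: The Milnor fiber.} Let $\epsilon_1$ be a small multiple of $|c|$. On $X_c\cap[\rho\leq\epsilon_1]$ the $v_i$ are close to $-c_i$, and the characters $\chi^n$ embed this set into $(\C^*)^2$. Up to isotopy, the image is $(S^1)^2$ times a polygon with the normal fan of $P$.

By Step 1, between $\epsilon_1$ and $\epsilon_0$ the only singular points of $X_c$ and the only critical points of $\rho$ are the points $x=y=0$, $h=c_i$ of $(*)$. The singularities are of type A. Their resolution is diffeomorphic to the smoothing that separates the $k_j$ linear factors. Then $h$ is a Lefschetz fibration near the axis, with annuli as fibers. So the Milnor fiber arises from $(S^1)^2\times(\mbox{polygon})$ by attaching $k_j$ two-handles over the $j$-th side, for each $j$. They are attached along circles of class $e_j$ in distinct fibers, with framing $-1$ relative to the fiber. For a factor $h-c_i$, the circle is $\arg z_j=\arg c_i$, that is,
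\[
\arg\chi^{n_j}=\arg c_i-\sum_k\eta_k(n_j)\arg(-c_k).\tag{$**$}
\]
The complement of a neighborhood of $D$ in $\Sigma$ has the same description, after the rotation $e_j\mapsto n_j$. To see this, move the centers of the blow-ups apart; the exceptional curves give the cores of the handles. Hence the two oriented manifolds are diffeomorphic. Their boundary is a torus bundle with hyperbolic monodromy, so $X_0$ is a cusp \cite{Ne}.

{\em Step 3: The compactification.} The resolved fiber $V_s$ and the surface $\Sigma$ are now obtained by gluing resolved cusps to the same manifold. By \cite{Wa}, the resulting orientation-preserving diffeomorphism between their links is isotopic to one induced by a real affine map. Its linear part sends the quadrant defining one cusp to plus or minus that of the other, because the two remaining quadrants would reverse the orientation. So it comes from a holomorphic or an antiholomorphic isomorphism of the cusps. In the second case we compose with the complex conjugation of $\Sigma$. After blowing up nodes, we get a diffeomorphism $V_s\to\Sigma$ respecting the classes $[D_i]$. By \cite[Theorem 5.14]{Fr2}, such a diffeomorphism respects the generic nef cones, and the pairs are deformation equivalent.

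{\em Step 4: Loops.} A class $\beta\in\Lambda$ is represented by the cores, taken with multiplicities $\beta\cdot E_{j,p}$, together with a chain in $(S^1)^2\times(\mbox{polygon})$. Let $c_1$ turn once around zero, and let $I$ index the factors $h-c_1$. By $(**)$, the circle with index $(j,p)$ sweeps out the torus $1-\eta_1(n_j)$ times if $(j,p)\in I$, and $-\eta_1(n_j)$ times otherwise. So $\beta$ returns to itself, and $\hat\beta$ changes by $\pm\,\beta\cdot\lambda_1$ times the torus class, where
\[
\lambda_1:=[Q_1]-\sum_{(j,p)\in I}E_{j,p}.
\]
The sign is the same for all $\beta$ and $Q_1$. Thus we get a closed loop in $\tilde S$ of class $\pm\lambda_1\in\pi_1(T)$.

All our families share the subfamily $c_1=\dots=c_r$. By (3.3), all these loops can therefore be taken in one component $\tilde S_L$. The image of its fundamental group in $\Lambda$ is $W$-invariant by (3.5). Taking $Q_1=P$ and permuting the $E_{j,p}$, we see that it contains all $\delta_{j,p}$. By the choice of $m$, it also surjects onto $\Lambda_0$. So it equals $\Lambda$.

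Finally, $m$ turns of $w$ rotate all $c_i$ once, which gives the class $\pm m\lambda$. As in (3.6), this yields the expansion of $\xi$ with exponent $\pm\lambda$. By (3.3), this exponent is positive, hence at least $1/m$, on all exceptional classes. So the sign is $+$, and $\lambda\in\operatorname{int}C$ by (3.1).\fin

\section{Deforming the arc}

\pp{5.1}
The function $w:Y\to\C$ is induced by an arc $\phi_0$ in $S$. For an Artin ring $A$, let $\cM(A)$ be the set of local homomorphisms $\phi:\cO_{S,0}\to A[[w]]$ that lift $\phi_0$. A deformation of the formal germ $\hat Y$ over $A$, together with a lift of $w$, is a deformation of $X_0$ over $A[[w]]$. By versality of $S$, the map $\cM\to{\rm Def}_{\hat Y}$ is smooth.

The germ $S$ is algebraic \cite{El}, and it is smooth at the good points. So the theorem of Grinberg--Kazhdan and Drinfeld \cite{GK,Dr} on arcs that are not contained in the singular locus applies. It gives
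\[
\cM\cong\cN\times\hat V
\]
with $\cN$ noetherian. The projection $T\cM\to T\cN$ of tangent spaces is $w$-adically continuous.

This $\cN$ is a finite model for the affine variety $Y$, too. Consider triples consisting of a deformation of $Y$, a point of $\cM$, and an isomorphism between the two induced deformations of $\hat Y$. They form a functor that is smooth over ${\rm Def}_Y$. Its map to $\cN$ is surjective on tangent spaces, because $T^1_Y$ is dense in $T^1_{\hat Y}$. Since $Y\setminus0$ has only hypersurface singularities, $T^2_Y=T^2_{\hat Y}$. So a triple lifts along a small extension whenever its image in $\cN$ does. Hence the map to $\cN$ is smooth.

\pp{5.2}
Give $\xi^\gamma$ the {\em weight} $\lambda\cdot\gamma$. For $\mu\in\Eff$ we have $\lambda\cdot\mu=\sum_j\mu_{j,0}\,(\eta_P(n_j)-1/m)$. By the convexity in (4.1), this is positive unless all $\mu_{j,0}$ vanish. So $\lambda$ is nef, and the only curves from $\Delta$ orthogonal to it are the $\delta_{j,p}$. Its stabilizer $W'\subseteq W$ is the group permuting $E_{j,1},\dots,E_{j,k_j}$ for each $j$. Define $a_{j,p}$ by
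\[
a_j(\zeta):=\prod_{p=1}^{k_j}\big(\zeta+\xi^{E_{j,p}}\big)=\zeta^{k_j}+\sum_{p<k_j}a_{j,p}\,\zeta^p .
\]
Then $a_{j,p}$ is the $W'$-orbit sum of $\xi^{\gamma_{j,p}}$, and it has weight $\ell_j-p/m$. These functions identify $T/W'$ with the product of the torus $T_0:=\Lambda_0\otimes\C^*$ (for $p=0$) and an affine space (for $p\geq1$).

Let $\cR'$ be the ring of $W'$-invariant series in the $\xi^\gamma$ having only finitely many terms below each weight. Since $\lambda\in\operatorname{int}C$, it contains the ring $\cR$ of all $W$-invariant series with support in $C^\vee$. By (4.2)(i), the $\Theta_\gamma$ with $\gamma\in\Gamma$ form a topological basis of $\cR$. The Laurent expansion of a bounded function on $T_L$ is supported in $C^\vee$. So $\Phi$ gives a local homomorphism $\Phi^*:\cO_{S,0}\to\cR$.

{\bf Lemma:} {\em $\cR$ has a topological basis $(b^\gamma)_{\gamma\in\Gamma}$ with $b^\gamma b^{\gamma'}=b^{\gamma+\gamma'}$, such that $b_{j,p}:=b^{\gamma_{j,p}}$ equals $a_{j,p}$ up to terms of higher weight.}

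{\bf Proof:}
For $\delta\in\Delta$, adjoin to $\Lambda$ a formal fundamental weight $\varpi_\delta$. The reflection in $\delta$ sends it to $\varpi_\delta+\delta$, and the other simple reflections fix it. As usual, the other elements of its orbit lie in $\varpi_\delta+\delta+\N\Delta$. Put
\[
\vartheta_\delta:=\sum_{x\in W\varpi_\delta}\xi^{x-\varpi_\delta},\qquad
b^\gamma:=\xi^\gamma\prod_{\delta\in\Delta}\vartheta_\delta^{\,\gamma\cdot\delta}.
\]
The product converges formally, since only finitely many effective classes have a given degree. All coefficients are non-negative, so we may apply reflections term by term. The reflection in $\delta$ multiplies $\vartheta_\delta$ by $\xi^{-\delta}$ and $\xi^\gamma$ by $\xi^{(\gamma\cdot\delta)\delta}$, and it fixes the other factors. So $b^\gamma$ is $W$-invariant. Its support lies in $\gamma+\N\Delta$. Hence the support is non-negative on the nef classes and on their $W$-translates, and $b^\gamma\in\cR$.

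Moreover, $b^\gamma-\Theta_\gamma$ involves only $\Theta_{\gamma'}$ with $0\neq\gamma'-\gamma\in\N\Delta$. So the $b^\gamma$ form a basis. The part of lowest weight of $b_{j,p}$ is the $W'$-orbit sum $a_{j,p}$.\fin

In particular, the $b_{j,p}$ may replace the $a_{j,p}$ as coordinates of $\cR'$. Every $b^\gamma$ is a monomial in them, with negative exponents only for $p=0$.

\pp{5.3} {\bf Proof} of Theorem (2.4):

{\em Step 1: Periods of a deformed arc.} By (3.6), the monodromy of $\phi_0$ lies in $W$. It fixes $\lambda$, so it lies in $W'$. Hence the $a_{j,p}(w)$ are single-valued. By (4.3), they have order at least $\ell_j-p/m$, with equality for $p=0$. Any lift of $a(w)$ to an $A((w))$-point of $T/W'$ defines a continuous homomorphism $\cR'\to A((w))$, because a nilpotent perturbation lowers the orders of monomials by a bounded amount.

For $w\neq0$, the stabilizer of the period point is the Weyl group of the singularities $(*)$, and it is contained in $W'$. So $\Phi$ induces a local isomorphism $T/W'\to S$ at $a(w)$. Its Taylor series along the arc has coefficients in $\C((w))$ and can be inverted over this field. Thus every $\phi\in\cM(A)$ determines a unique lift
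\[
\ev_\phi:\cR'\to A((w))\qquad\mbox{with}\qquad\ev_\phi\circ\,\Phi^*=\phi .
\]
For fixed $g\in\cR'$, the value $\ev_\phi(g)$ is a power series in $\phi-\phi_0$ with coefficients in $\C((w))$.

Let $\cB\subseteq\cM$ be the closed subfunctor defined by $\ev_\phi(\cR)\subseteq A[[w]]$. By (5.2), {\em $\cB(A)$ is the set of lifts of the $b_{j,p}(w)$ to $A[[w]]$ such that $(b_{j,0})\in T_0$ and $b^\gamma\in A[[w]]$ for all $\gamma\in\Gamma$.} Indeed, such a tuple defines a continuous homomorphism $\cR\to A[[w]]$, and composing with $\Phi^*$ recovers $\phi$.

{\em Step 2: Every $\C[[t]]$-point of $\cM$ lies in $\cB$.} First let $\phi(w,t)$ be convergent. Near a circle $|w|=w_0$, and for small $t$, it lifts to $T_L/W'$. The series $\ev_\phi(\Theta_\gamma)$ is the Laurent expansion of the holomorphic function $\Theta_\gamma$ there. By (3.6), this function extends to the disc $|w|\leq w_0$ for each fixed $t$. So it has no polar part, and $\phi$ lies in $\cB$.

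By Artin approximation, an arbitrary $\phi=\phi_0+t\phi_1$ is a $(w,t)$-adic limit of convergent maps of the same form. Modulo any power of $t$, the series $\ev_\phi(\Theta_\gamma)$ depends continuously on $\phi$, by Step 1. So it has no polar part either.

{\em Step 3: The $\C[[t]]$-points of $\cB$.} On the central arc, $b_{j,0}$ has order $\ell_j$. For $1\leq p<\ell_j$, the order of $b_{j,p}$ is an integer $\geq\ell_j-p/m$, hence $\geq\ell_j$. By Weierstrass preparation and division, arbitrary lifts can be written uniquely as
\[
b_{j,0}=F_{j,0}\,U_j,\qquad b_{j,p}=F_{j,p}+F_{j,0}\,G_{j,p}\quad(1\leq p<\ell_j).
\]
Here the $U_j$ are units, and $F$ is a deformation of the origin of the affine space in (2.3). The condition $(b_{j,0})\in T_0$ splits into the same conditions for $(F_{j,0})$ and for $(U_j)$.

The ring $\C[[w,t]]$ is factorial. So $b^\gamma$ is regular if and only if $\gamma\cdot\ord_cb\geq0$ at every root $c$ of $\prod_jF_{j,0}$ in the algebraic closure of $\C((t))$. By (4.1) and (4.2)(ii), these conditions for all $\gamma\in\Gamma$, together with $(F_{j,0})\in T_0$, say that for each $c$ there is an admissible $f$ with $\mu(f)\preceq\ord_cb$. Now $\mu_{j,p}(f)\leq\ord_cF_{j,0}$, and $\mu_{j,p}(f)=0$ for $p\geq\ell_j$. Hence we may replace $\ord_cb$ by $\ord_cF$. The condition therefore means exactly that $F$ is a point of $Z_P$. The remaining data $(U_j)\in T_0$, $G_{j,p}$, and $b_{j,p}$ for $p\geq\ell_j$ are free. They form a smooth factor $\hat V'$.

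{\em Step 4: Conclusion.} Consider the smallest closed subfunctor of $\cM$ that contains all $\C[[t]]$-points. By (5.1) it is $\cN_{\rm red}\times\hat V$. By Steps 2 and 3 it is $\hat Z_P\times\hat V'$, where $\hat Z_P$ is the completion at the origin. So we have a smooth map $\cN_{\rm red}\times\hat V\to\hat Z_P$.

Choose a finite-dimensional subspace $V_1\subseteq V$ such that the restriction to $\cN_{\rm red}\times\hat V_1$ is still surjective on tangent spaces. A point of this space lifts along a small extension whenever its image in $\hat Z_P$ does. So the restriction is smooth, and $\cN\times\hat V_1$ is the required finite model.\fin

\section{General fibers and one-parameter families}

\pp{6.1}
A prime type $\mu$ with polygon $Q$ occurring in a decomposition of $P$ is the class of an irreducible curve on $\Sigma$. Its self-intersection is
\[
\mu\cdot\mu=2\operatorname{area}(Q)-\sum_j\sum_{p\geq1}(\mu_{j,p-1}-\mu_{j,p})^2 .
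\]
Either this equals $-2$, or it is non-negative and $\mu$ is nef.

Call a $\C[[t]]$-point of $\cM$ {\em general of type $\cD$} if it lies only on the component belonging to $\cD$, and if the vectors $\ord_cb$ from Step 3 are exactly the members of $\cD$. Such points exist by (2.3). The condition is open in the $(w,t)$-adic topology, so there are convergent ones.

{\bf Theorem:} {\em Let exactly $r'$ members of $\cD$ have non-negative self-intersection. Then the general fiber over the component belonging to $\cD$ has exactly $r'$ singular points. More precisely, the nearby fibers of a convergent general family of type $\cD$ have at least $r'$ singular points, with equality after a perturbation of arbitrarily high order in $t$. The component is a smoothing component if and only if $r'=0$.}

{\bf Proof:}
{\em Step 1: For small $t\neq0$, the disc $\phi(\cdot,t)$ has exactly $r'$ bad points.} Let $\Gamma^+\subseteq\Gamma$ consist of the elements that are positive on all non-zero nef classes in $\Lambda$. By the proof of (5.2), the $\Theta_\gamma$ and the $b^\gamma$ with $\gamma\in\Gamma^+$ generate the same ideal of $\C[[w,t]]$. These $\Theta_\gamma$ vanish at the bad points, since the class $\lambda'$ of (3.6) is $W$-conjugate to a nef class. At a good point, the power sums $\Theta_{k\gamma}$, $k\geq1$, cannot all vanish. So the ideal defines the bad locus.

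The ideal contains $\prod_jb_{j,0}$. A root $c$ of this product is thus bad if and only if $\gamma\cdot\ord_cb>0$ for all $\gamma\in\Gamma^+$. This holds if $\ord_cb$ is nef. It fails if $\ord_cb$ is a $(-2)$-curve $\delta$, as the nef and big class $2m\lambda+m(\lambda\cdot\delta)\,\delta$ shows.

{\em Step 2: Lower bound.} Replace $w$ by $w+t^Nl$, with $N$ large and $l$ a general linear form. This keeps the family of threefolds, and it changes $\phi$ only modulo $t^N$. By Sard's theorem, for almost all $t$ the new function has only non-degenerate critical points on the smooth part of the threefold. So its $r'$ bad fibers pass through singular points. If $r'>0$, then by Step 1 every convergent family on this component, general or not, has a bad point. The same argument shows that it is not a smoothing.

{\em Step 3: Upper bound.} Let $\partial_1,\partial_2,\dots$ be finitely many generators of the module of vector fields on $S$. Compose $\phi$ with $\exp(t^N\sum\alpha_i\partial_i)$. By openness of versality, $S$ splits off, at each of its points, the smooth versal bases of the rational double points of the fiber. For $t\neq0$, the parameters $\alpha_i$ map submersively to these bases, whose total spaces are smooth. By Sard's theorem, for general $\alpha$ the four-dimensional total space is smooth away from $t=0$ and from the non-rational points of the surface fibers. Near the origin, the function $t$ has no critical point on this smooth part. Each bad fiber has only one non-rational point, since a cusp has geometric genus one. So the nearby threefolds have at most $r'$ singular points.\fin

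{\bf Remark:} A $(-2)$-curve is the only effective divisor in its class. So the type of its equation is prime and determines this equation up to a unit. By \cite[Theorem 3.5]{CFP}, the products of such equations are the $0$-mutable polynomials. The case $r'=0$ therefore gives the bijection of \cite[Conjecture A]{CFP}.

\pp{6.2}
The infinite series of one-parameter families in \cite[\S4]{A2} have the degrees $-R$ with
\[
R=qR^*-p\,s^j\notin\operatorname{int}\sigma^\vee,\qquad2\leq q\leq\ell_j .
\]
Along the $j$-th axis, such a family is $xy=u^{\ell_j}+t\,u^{\ell_j-q}z_j^p$. Along the other axes its Kodaira--Spencer class vanishes, because $R$ is not a constant $\geq2$ on any other edge.

{\bf Theorem:} {\em If this family lies on the component belonging to $\cD$, then $\mu_{j,p}(\cD)\leq\ell_j-q$. A set of these families lies on a common component if and only if some admissible polynomial with Newton polygon $P$ is mutable in all of their degrees.}

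{\bf Proof:}
The first claim implies ``only if'', since $\mu(\cD)$ is the type of such a polynomial. Conversely, \cite[Theorem 1.1]{F2} provides a deformation over a smooth base that contains the one-parameter families for all mutations of a given polynomial.

For the first claim we may assume $p<q$, by (2.2). Lift the family to $\cM$, and let a dot denote the derivative at $t=0$. Put
\[
\kappa:=\max_{i,k}\,\big(\ell_i-k/m-\ord_w\dot a_{i,k}\big).
\]
Let $g_i(\zeta,w)$ collect the terms of $\dot a_i(\zeta)$ that attain this maximum. By (5.2), they are also the corresponding terms of $\sum_k\dot b_{i,k}\zeta^k$. So they contain no negative powers of $w$, and $\deg_\zeta g_i\leq m(\ell_i-\kappa)$.

We compare them with the deformations of the $m$ singular points of type A$_{\ell_i-1}$ that the fiber of $w$ has on the $i$-th axis. At $t=0$, the roots of $a_i$ form $m$ groups of $\ell_i$ equal ones, one group for each such point. The monodromy of $w$ permutes the groups cyclically. After multiplying $\zeta$ and $a_i$ by constants, the leading form of $a_i$ is therefore $(\zeta^m-w)^{\ell_i}$.

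Rescale $\zeta$ and $z_i$ by $w^{1/m}$, and let $w\to0$. Near the singular points, the surface with its $2$-form tends to
\[
xy=(z_i^m-1)^{\ell_i},\qquad\Omega=\pm(2\pi\sqrt{-1})^{-2}\,d\log x\wedge d\log z_i .
\]
In a deformation $xy=g(z_i)$ of this model, the periods $\xi^\delta$ of the vanishing cycles are the ratios of the roots of $g$. (Step 4 of (4.4) excludes their inverses.) They are also the ratios of the roots of $a_i$. The centered symmetric functions of the logarithmic periods vanish at $t=0$. So their derivatives depend only on the local Kodaira--Spencer class and, continuously, on the initial surface and form.

Thus the class of $\dot a_i$ and the local Kodaira--Spencer classes are related by a linear isomorphism whose limit is the identity of $\C[\zeta]/(\zeta^m-1)^{\ell_i-1}$. After rescaling, the former is $w^{-\kappa}\big(g_i(\zeta,1)+o(1)\big)$. The latter vanish for $i\neq j$, and for $i=j$ they equal
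\[
w^{-q+p/m}\big((\zeta^m-1)^{\ell_j-q}\zeta^p+o(1)\big).
\]
Hence $\kappa\geq q-p/m>1$. By the degree bound, the $g_i$ are then determined by their classes. They do not all vanish, so $\kappa=q-p/m$ and $g_j=(\zeta^m-w)^{\ell_j-q}\zeta^p$.

Consequently $\dot b_{j,p}$ has order exactly $\ell_j-q$, while $\dot b_{j,0}$ has larger order. By the formulas in Step 3 of (5.3), $\dot F_{j,p}$ has order $\ell_j-q$. On $Z_\cD$, however, $F_{j,p}/t$ is divisible, after a base change in $t$, by a monic polynomial that reduces to $w^{\mu_{j,p}(\cD)}$. So $\mu_{j,p}(\cD)\leq\ell_j-q$.\fin

\pp{6.3} {\bf Examples:}
In (2.5), both prime types have self-intersection $-2$, so both components are smoothing components. The families with $R=2R^*-s^1$ and $R=3R^*-2s^1$ lie only on the component for $a=2$. The family with $R=2R^*-s^3$ lies only on the one for $a=3$.

Now let $P$ be twice the hexagon with edges $\pm(1,0)$, $\pm(0,1)$, $\pm(1,1)$. The polynomials
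\[
1+x+xy,\quad1+y+xy\qquad\mbox{and}\qquad1+x,\quad1+y,\quad1+xy
\]
have $\mu_{j,p}=0$ for $p\geq1$, and every summand of $P$ is a sum of their polygons. So they give all prime types, and each has self-intersection $-2$. There are three components, all of them smoothing components: we can use each triangle twice, each segment twice, or all five polygons once.

On the last component, the six polynomials $F_{j,0}$ are $(w-c_i)(w-c'_k)$ with $i\leq2$ and $k\leq3$, and the $F_{j,1}$ are free. The points $(c;c')=(a,a;b,b,b)$ and $(b,b;a,a,a)$ of the normalization have the same image. They come arbitrarily close to the origin, so this smoothing component is not normal.

\end{document}
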